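\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
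\newcommand{\ol}{\overline}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\der}{\mathrm{der}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}

\title[A short proof of Andr\'e-Pink-Zannier in abelian type]
{A short proof of the generalised Andr\'e-Pink-Zannier conjecture
for Shimura varieties of abelian type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Richard and Yafaev that the generalised
Andr\'e-Pink-Zannier conjecture holds for Shimura varieties of abelian type.
An isogeny class meets a product of Shimura varieties in finitely many product
sets. The Pila-Zannier induction can therefore be run inside a single isogeny
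class, where the Masser-W\"ustholz theorem supplies the Galois bounds.
A last section reproves their result for arbitrary Shimura varieties under the
uniform integral Tate conjecture, without the $p$-adic Kempf-Ness theorem.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article is about the following statement. Hecke orbits are defined
in~\S\ref{sec:def}.

\begin{conj}[Generalised Andr\'e-Pink-Zannier]\label{APZ}
An irreducible subvariety of a Shimura variety is weakly special as soon as the
points it shares with one generalised Hecke orbit are Zariski dense in it.
\end{conj}

The question goes back to Andr\'e~\cite{Andre} and Pink~\cite{Pink}. This
formulation is due to Richard and Yafaev~\cite{RY1}, who also recount its
history.

Orr~\cite{Orr}, extending a method of Habegger and Pila~\cite{HP}, studied
isogeny classes in $\cA_g$ by combining point counting with the isogeny theorem
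of Masser and W\"ustholz. He settled the case of curves. In higher dimension he
showed that the subvariety is a product $S_1\times Z_2$ inside a special
subvariety $S_1\times S_2$. His induction stopped there, because such a product
need not come from a decomposition of the abelian varieties.

Richard and Yafaev introduced Hecke orbits that behave well under projection to
$S_2$, and proved Conjecture~\ref{APZ} under a Mumford-Tate
hypothesis~\cite{RY1}. They then obtained the following result.

\begin{theorem}[{\cite[Th.~1.3]{RY2}}]\label{main}
Let $Sh_K(G,X)$ be of abelian type and let $\Sigma$ be a subset of the
generalised Hecke orbit of one of its points. Then the Zariski closure of
$\Sigma$ is a finite union of weakly special subvarieties.
\end{theorem}

They deduce it from a conditional statement about all Shimura varieties.

\begin{theorem}[{\cite[Th.~1.4]{RY2}}]\label{main2}
Let $(G,X)$ be any Shimura datum, and let $x_0\in X$ satisfy the uniform integral
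Tate conjecture (Def.~\ref{def:Tate}). Then the same conclusion holds for the
subsets $\Sigma$ of the geometric Hecke orbit of $[x_0,1]$ in $Sh_K(G,X)$.
\end{theorem}

Their route to Theorem~\ref{main} passes through a uniform version of Faltings'
theorem (itself taken from work of Masser and W\"ustholz), Serre's independence
theorem, Nori theory, and a $p$-adic Kempf-Ness theorem proved by invariant
theory over $\Z_p$. See~\cite{Richard} for recent extensions built on this
approach.

We prove both theorems, using no result of~\cite{RY1,RY2}. Our proof of
Theorem~\ref{main} needs no Galois representation, no canonical model and no
$p$-adic estimate. It returns to Orr's argument and finishes the induction by
\emph{slicing instead of projecting}. An isogeny class meets $S_1\times S_2$ in a
finite union of product sets, whether or not the abelian varieties decompose.
So if it is dense in $S_1\times Z_2$, the same isogeny class is dense in a
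suitable slice $\{a\}\times Z_2$. The induction never changes the ambient variety
or the orbit, and a Galois bound is needed only once.

Beyond standard facts on algebraic groups and Shimura varieties, this proof
quotes the isogeny theorem and the usual tools of the Pila-Zannier method, which
\cite{RY2} also needs: Pila-Wilkie counting, definability of the uniformisation,
Ax-Lindemann, and Ullmo's geometric Andr\'e-Oort theorem. Each is stated where it
is used. Orr's results on Conjecture~\ref{APZ} are not used.

Several ideas are borrowed. The finite height and the parametrisation of an orbit
by rational points are from~\cite{RY1}. Proposition~\ref{prop:funct} is
in~\cite[\S2]{RY1}, where one inclusion of its first part is left as an unused
remark. Lemma~\ref{lem:height} is a form of the main result of~\cite[\S5]{RY1};
we derive it in a few lines from the polarisation. The relation of
\S\ref{sec:Tate} to~\cite{RY2} is described at the start of that section.

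\subsection*{Outline of the paper}
Section~\ref{sec:def} contains the definitions. Section~\ref{sec:proof} carries
out the induction and reduces both theorems to the later sections.
Section~\ref{sec:funct} proves the product structure and
Section~\ref{sec:count} the counting statement. The Galois bound in abelian type
is in Section~\ref{sec:ab}, which completes the proof of Theorem~\ref{main}.
Section~\ref{sec:Tate} is needed only for Theorem~\ref{main2}.

We write $f\ll g$ if $f\leq cg$, and $f\preccurlyeq g$ if $f\leq cg^\kappa$, for
constants $c,\kappa>0$. Subvarieties are closed and defined over $\CC$. The Lie
algebra of a $\Q$-group is a $\Q$-vector space.

\section{Hecke orbits and Galois hypotheses}\label{sec:def}

\subsection{Hecke orbits}
Let $(G,X)$ be a Shimura datum~\cite{Deligne} and $X^+$ a connected component of
$X$. For $x\in X$, let $M_x\leq G$ be the Mumford-Tate group of $x$ and $\fm_x$
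its Lie algebra. The group $M_x$ is connected and reductive. By its minimality, a
$\Q$-homomorphism $\phi$ defined on $M_x$ is determined by $\phi\circ x$, and
$\phi(M_x)=M_{\phi\circ x}$.

The \emph{generalised Hecke orbit} $\cH(x)$ is the set of points of $X$ of the
form $\phi\circ x$, with $\phi:M_x\to G$ a $\Q$-homomorphism. The \emph{geometric
Hecke orbit} $\cH^g(x)$ is obtained by also requiring $\phi$ to be conjugate to
the inclusion under $G(\ol{\Q})$, or equivalently under $G(\CC)$. Both sets are
$G(\Q)$-stable. The corresponding orbits of a point $[x,g]\in Sh_K(G,X)$ are the
images of $\cH(x)\times G(\A_f)$ and $\cH^g(x)\times G(\A_f)$.

As $M_x$ is connected, $x'\in\cH^g(x)$ if and only if
\begin{equation}\label{eq:class}
x'=gxg^{-1}\quad\text{and}\quad \Ad(g)\,\fm_x\subseteq\fg
\qquad\text{for some }g\in G(\CC).
\end{equation}
In that case $\Ad(g)\fm_x=\fm_{x'}$, so this is an equivalence relation. Its
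equivalence classes in $X^+$ will simply be called \emph{classes}.

\subsection{Polynomial Galois bounds}\label{sec:setting}
Assume that $G$ is adjoint. Let $\Gamma$ be a neat arithmetic subgroup of
$G(\Q)\cap G(\R)^+$, and let $\pi:X^+\to S=\Gamma\backslash X^+$ be the quotient
map. Fix a $\Gamma$-stable lattice $\fg_\Z\subseteq\fg$, scaled so that it is
closed under the bracket.

Let $\cO\subseteq X^+$ be a finite union of classes, with a base point chosen in
each. Let $x\in\cO$, let $x_0$ be the base point of its class, and put
$\fm=\fm_{x_0}$ and $\fm_\Z=\fm\cap\fg_\Z$. There is a unique $\Q$-homomorphism
$\phi$ with $x=\phi\circ x_0$. We denote its differential by
$\psi_x:\fm\to\fg$, and define the \emph{finite height}
\[
H_f(x)=\min\{N\in\Z_{\geq1} : N\psi_x(\fm_\Z)\subseteq\fg_\Z\}.
\]
For $\gamma\in\Gamma$ we have $\psi_{\gamma x}=\Ad(\gamma)\psi_x$, so $H_f$ is a
function on $\pi(\cO)$.

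\begin{definition}\label{def:bounds}
The set $\cO$ \emph{has polynomial Galois bounds} if, for some choice of $\Gamma$,
$\fg_\Z$ and base points, $S$ has a model over a finitely generated field
$k\subseteq\CC$ such that $\pi(\cO)$ is a $\Gal(\ol k/k)$-stable subset of
$S(\ol k)$ on which
\[
H_f(s)\preccurlyeq[k(s):k].
\]
\end{definition}

\subsection{Uniform integral Tate conjecture}
This subsection concerns only Theorem~\ref{main2}. Let $(G,X)$ be any Shimura
datum, let $x_0\in X$ and put $M=M_{x_0}$. Over a large enough finitely generated
field $E\subseteq\CC$, the point $x_0$ has a Galois representation
\cite[Def.~3.1]{RY1}. This is a continuous homomorphism
$\rho:\Gal(\ol E/E)\to M(\A_f)$ such that $\sigma[x_0,1]=[x_0,\rho(\sigma)]$ in
the canonical model attached to $(M,M(\R)\cdot x_0)$, at every level. Canonical
models are functorial, so for every morphism $\phi$ from this Shimura datum to
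another one,
\begin{equation}\label{eq:rho}
\sigma[\phi\circ x_0,1]=[\phi\circ x_0,\phi(\rho(\sigma))].
\end{equation}
Fix a faithful representation $G\leq GL(d)$, which gives integral models. Let $U$
be the image of $\rho$. The following restates~\cite[Def.~2.1 and~2.3]{RY2}.

\begin{definition}\label{def:Tate}
The point $x_0$ \emph{satisfies the uniform integral Tate conjecture} if:
\begin{enumerate}
\item for each prime $p$, the neutral component of the Zariski closure of
$U\cap M(\Z_p)$ is reductive and has the same centraliser in $G_{\Q_p}$ as
$M_{\Q_p}$;
\item for each $D$, and for $p$ large in terms of $D$, the reduction modulo $p$ of
any subgroup of index at most $D$ of $U\cap M(\Z_p)$ acts semisimply on
$\ol\F_p^{\,d}$ and has the same centraliser in $G_{\F_p}$ as $M_{\F_p}$.
\end{enumerate}
\end{definition}

\section{Proof of the main result}\label{sec:proof}

\subsection{The induction}
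By Moonen~\cite[Th.~4.3]{Moonen}, an irreducible subvariety is weakly special if
and only if it is totally geodesic. In particular the notion is insensitive to
replacing $\Gamma$ by a commensurable group.

\begin{theorem}\label{thm:criterion}
Assume that $\cO$ has polynomial Galois bounds. Let $Z$ be an irreducible
subvariety of a quotient of $X^+$ by an arithmetic subgroup of $G$. If the image
of $\cO$ meets $Z$ in a Zariski dense set, then $Z$ is weakly special.
\end{theorem}

For a subvariety $Z\subseteq S$, let $Z^{ws}$ be the Zariski closure of the union
of the weakly special subvarieties of positive dimension contained in $Z$. We use
the geometric part of the Andr\'e-Oort conjecture.

\begin{theorem}[Ullmo \cite{Ullmo}, with \cite{KUY}; see also \cite{RU}]
\label{thm:Ullmo}
Let $Z\subseteq S$ be irreducible, with $Z=Z^{ws}$. There are a Shimura subdatum
$(H,X_H)$ and a decomposition $H^{\ad}=H_1\times H_2$ over $\Q$, giving
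$X_H^+=X_1\times X_2\subseteq X^+$ with $\dim X_1>0$, such that
\[
Z=f(S_1\times Z_2).
\]
Here $S_i$ is an arithmetic quotient of $X_i$, the finite morphism
$f:S_1\times S_2\to S$ is induced by the inclusion, and $Z_2\subseteq S_2$ is an
irreducible subvariety. The factor $X_2$ may be a point.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
The set $\cO$ is stable under $G(\Q)\cap G(\R)^+$. Passing through a common
finite cover, we may thus assume that $Z\subseteq S$, with $\Gamma$ as in
Def.~\ref{def:bounds}. We use induction on $\dim Z$. Points are weakly special,
so let $\dim Z>0$.

By Proposition~\ref{prop:count}, only finitely many points of $\pi(\cO)\cap Z$ lie
outside $Z^{ws}$. Hence $Z=Z^{ws}$, and $Z=f(S_1\times Z_2)$ as in
Theorem~\ref{thm:Ullmo}. By Corollary~\ref{cor:product},
\[
f^{-1}(\pi(\cO))=(A_1\times B_1)\cup\dots\cup(A_r\times B_r)
\]
for non-empty subsets $A_i\subseteq S_1$ and $B_i\subseteq S_2$. As $f$ is finite,
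this set meets the irreducible variety $S_1\times Z_2$ in a dense set. So
$B_i\cap Z_2$ is dense in $Z_2$ for some $i$. Choose $a\in A_i$ and put
\[
Z'=f(\{a\}\times Z_2)\subseteq S.
\]
Then $\pi(\cO)\cap Z'$ is dense in $Z'$ and $\dim Z'<\dim Z$. By induction $Z'$ is
totally geodesic. Since $X_1\times X_2$ is totally geodesic in $X^+$, it follows
that $Z_2$, then $S_1\times Z_2$, and finally $Z$ are totally geodesic.
\end{proof}

\subsection{Proof of Theorems~\ref{main} and~\ref{main2}}
Let $Z$ be an irreducible component of the closure of $\Sigma$, so that
$\Sigma\cap Z$ is dense in $Z$. Let $x_0\in X$ be the point defining the orbit,
and $X^+$ its component. By real approximation, $G(\Q)$ is transitive on the
components of $X$. So the component of $Sh_K(G,X)$ containing $Z$ is the image of
some $X^+\times\{g\}$. It is a quotient of $X^+$ by an arithmetic subgroup of
$G^{\ad}$. The Hecke orbit meets it in the image of $\cH(x_0)\cap X^+$,
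respectively $\cH^g(x_0)\cap X^+$.

By Proposition~\ref{prop:funct} these sets are finite unions of classes of the
adjoint datum, the second being the class of $x_0$. As $Z$ is irreducible, the
image of one class meets $Z$ in a dense set. By Theorem~\ref{thm:ab},
respectively Theorem~\ref{thm:Tate}, this class lies in a set $\cO$ with
polynomial Galois bounds. Theorem~\ref{thm:criterion} applies.\qed

\section{Functoriality of Hecke orbits}\label{sec:funct}

\begin{proposition}\label{prop:funct}
Let $(G,X)$ be any Shimura datum.
\begin{enumerate}
\item The classes in $X^+$ are the same for $(G,X)$ and for its adjoint datum.
\item If $G^{\ad}=G_1\times G_2$ and accordingly $X^+=X_1\times X_2$, then every
class is the product of a class in $X_1$ and a class in $X_2$.
\item For $x_0\in X$, the set $\cH(x_0)\cap X^+$ is a finite union of classes.
\end{enumerate}
\end{proposition}

\begin{proof}
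Write $\fg=\mathfrak z\oplus\fg_1\oplus\fg_2$, where $\mathfrak z$ is the centre;
for (1) take $G_2=1$. The projection of $\fm_x$ to $\fg_i$ is $\fm_{x_i}$, where
$x_i$ is the image of $x$ in $X_i$. An element $g\in G(\CC)$ acts on $\fg_\CC$ as
$(1,\Ad g_1,\Ad g_2)$, and every pair $(g_1,g_2)$ occurs. So $\Ad(g)\fm_x$
consists of rational vectors if and only if both $\Ad(g_i)\fm_{x_i}$ do.
Moreover $gxg^{-1}=x'$ if and only if $g_ix_ig_i^{-1}=x_i'$ for $i=1,2$. Indeed,
all points of $X$ have the same image in $G^{\ab}$, the map
$G\to G^{\ad}\times G^{\ab}$ has finite kernel, and the Deligne torus is
connected. In view of~\eqref{eq:class}, this proves (1) and (2).

The set in (3) is clearly a union of classes. Put $M=M_{x_0}$. By (1) it is enough
to show that the $\Q$-homomorphisms $\phi:M\to G^{\ad}$ with
$\phi\circ x_0\in X^+$ lie in finitely many $G^{\ad}(\CC)$-conjugacy classes. From
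now on let $\fg=\Lie G^{\ad}$ and $n=\dim\fg$.

We first show that the representations $\Ad\circ\phi$ fall into finitely many
isomorphism classes over $\ol\Q$. Let $\mu$ be the Hodge cocharacter of $x_0$. The
homomorphism
\[
\delta\longmapsto(\langle\sigma\delta,\mu\rangle)_\sigma
\]
on the characters of $M$ is injective, because $\mu$ factors through no proper
$\Q$-subgroup of $M$. Here $\sigma$ runs through a finite quotient of
$\Gal(\ol\Q/\Q)$. If $\delta$ is the determinant of an irreducible summand of
$\Ad\circ\phi$, so is each $\sigma\delta$, as $\phi$ is rational. The weights of
$\phi\circ\mu$ on $\fg_\CC$ lie in $\{-1,0,1\}$, so
$|\langle\sigma\delta,\mu\rangle|\leq n$. This leaves finitely many $\delta$.
There are only finitely many irreducible representations of $M$ with given
dimension and determinant. Indeed these data fix the character of the connected
centre, and Weyl's dimension formula leaves finitely many restrictions to
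$M^{\der}$.

We finish with Richardson's tangent space argument~\cite[\S3]{Ri67}. Let $Y$ be
the variety of Lie algebra homomorphisms $\psi:\fm_\CC\to\fg_\CC$ for which
$\ad\circ\,\psi$ lies in a given $GL(\fg_\CC)$-orbit. A tangent vector to $Y$ at
$\psi$ is a map $[A,\ad\psi(\cdot)]$, with $A\in\End(\fg_\CC)$, that takes its
values in $\ad\fg_\CC$. Applying a $G^{\ad}$-equivariant projection
$\End(\fg_\CC)\to\ad\fg_\CC$, we may take $A\in\ad\fg_\CC$. So the vector is
tangent to the $G^{\ad}(\CC)$-orbit of $\psi$. All these orbits are therefore open
in $Y$, and they are finite in number.
\end{proof}

\begin{corollary}\label{cor:product}
Let $(H,X_H)$ be a subdatum of $(G,X)$, with $H^{\ad}=H_1\times H_2$ and
$X_H^+=X_1\times X_2\subseteq X^+$. Each class in $X^+$ meets $X_1\times X_2$ in a
finite union of product sets.
\end{corollary}

\begin{proof}
The intersection is a union of classes of $(H,X_H)$, because
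$H(\CC)\leq G(\CC)$. If it contains $x$ and $x'=\phi\circ x$, then
$\phi(M_x)=M_{x'}\leq H$. So it lies in one generalised Hecke orbit of $(H,X_H)$.
Apply (3) and (2) of Proposition~\ref{prop:funct} to $(H,X_H)$.
\end{proof}

\section{Heights and point counting}\label{sec:count}

\subsection{Statement}
We work in the setting of~\S\ref{sec:setting}.

\begin{proposition}\label{prop:count}
Let $\cO$ and $S$ be as in Def.~\ref{def:bounds}. For every subvariety
$Z\subseteq S$, the set $\pi(\cO)\cap(Z\smallsetminus Z^{ws})$ is finite.
\end{proposition}

Since $G$ is adjoint, a point $x\in X^+$ is determined by the derivative at $0$ of
$t\mapsto x(e^{it})$. We use this to view $X^+$, with its usual semi-algebraic
structure, as an adjoint orbit of $G(\R)^+$ in $\fg_\R$. For a base point $x_0$ we
then have $x_0\in\fm_\R$, and $\psi_x(x_0)=x$ on its class. The maps $\psi_x$ are
rational points of the variety $W\subseteq\Hom(\fm,\fg)$ defined as the $G$-orbit
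of the inclusion.

We use three known results. Definable means definable in
$\R_{\mathrm{an},\exp}$.

\smallskip
\emph{Fundamental sets} (\cite[\S\S12--13]{Borel}, \cite[\S3.1, \S4]{KUY}).
There is a semi-algebraic set $\cF=J\,\Omega\,A_t\cdot x_*\subseteq X^+$ on which
$\pi$ is surjective and definable. Here $x_*\in X^+$, the set $J\subseteq G(\Q)$
is finite, and $\Omega$ is a compact subset of $P(\R)$ for a minimal
$\Q$-parabolic subgroup $P$. For a maximal $\Q$-split torus $A\leq P$ and some
$t>0$, the set $A_t$ consists of the $a\in A(\R)^+$ with $\alpha(a)\geq t$ for all
simple roots $\alpha$. The elements $a^{-1}\omega^{-1}a$, for $a\in A_t$ and
$\omega\in\Omega$, stay in a compact set.

\smallskip
\emph{Counting} (Pila-Wilkie, in the form~\cite[Th.~3.6]{Pila}).
For a definable set $Y$ and $\varepsilon>0$, the rational points of $Y$ of height
at most $T$ are covered by $O(T^\varepsilon)$ blocks contained in $Y$. A block is
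connected, and near each of its points it coincides with a semi-algebraic set.

\smallskip
\emph{Ax-Lindemann} (\cite{KUY}).
Realise $X^+$ as a bounded symmetric domain. If $C$ is an irreducible analytic
component of the intersection of $X^+$ with a complex algebraic set, then the
Zariski closure of $\pi(C)$ is weakly special.

\subsection{Archimedean size}

\begin{lemma}\label{lem:height}
For $x\in\cO\cap\cF$, the height of the rational point $\psi_x$ is
$\preccurlyeq H_f(x)$.
\end{lemma}

\begin{proof}
We may fix the class of $x$. Put $N=H_f(x)$. This is a common denominator for the
matrix of $\psi_x$, so we need only bound its real norm. Write $x=g\cdot x_*$ with
$g=\gamma\omega a\in J\Omega A_t$, and put $\psi'=\Ad(g)^{-1}\psi_x$. Then $\psi'$
belongs to $\{\psi\in W(\R):\psi(x_0)=x_*\}$. This set is compact: $W(\R)$ is a
finite union of $G(\R)^+$-orbits, and the stabiliser of $x_*$ is compact. It
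remains to show that $\alpha(a)\preccurlyeq N$ for every simple root $\alpha$.
Together with $\alpha(a)\geq t$, this gives $\norm{\Ad g}\preccurlyeq N$.

Let $e_1,\dots,e_r$ be a basis of $\fm_\Z$. As $M_{x_0}$ is connected,
$\Ad x_0(i)$ lies in the unital real algebra generated by the $\ad e_j$. Write it
as a non-commutative polynomial in them, say of degree $\ell$. By conjugation, the
Cartan involution $\Ad x(i)$ is the same polynomial in the $\ad\psi_xe_j$.

Let $B$ be the Killing form and let $0\neq w\in\fg_\Z$. Since
$B(w,\Ad x(i)\,w)<0$, some monomial $Q$ of degree at most $\ell$ has
$B(w,Q(\ad\psi_xe_j)\,w)\neq0$. This number lies in $N^{-\ell}\Z$. As $B$ is
invariant and $\psi'$ is bounded,
\begin{equation}\label{eq:short}
N^{-\ell}\leq\bigl|B\bigl(g^{-1}w,\;Q(\ad\psi'e_j)\,g^{-1}w\bigr)\bigr|
\ll\norm{g^{-1}w}^2 .
\end{equation}
Fix a non-zero rational vector $w_\alpha$ in the root space of $\alpha$, with
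$Jw_\alpha\subseteq\fg_\Z$. For $w=\gamma w_\alpha$ we have
\[
g^{-1}w=\alpha(a)^{-1}\,(a^{-1}\omega^{-1}a)\,w_\alpha ,
\]
which has norm $\ll\alpha(a)^{-1}$. So~\eqref{eq:short} gives
$\alpha(a)\ll N^{\ell/2}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:count}}
Let $k'\supseteq k$ be a finitely generated field over which $Z$ and $Z^{ws}$ are
defined. Let $s\in\pi(\cO)\cap(Z\smallsetminus Z^{ws})$ and $d=[k(s):k]$. Since
$k'\cap\ol k$ is finite over $k$, the point $s$ has $\gg d$ conjugates over $k'$.
They all lie in $\pi(\cO)\cap(Z\smallsetminus Z^{ws})$ and have degree $d$ over
$k$. Lift each of them to a point $x\in\cO\cap\cF$. By Def.~\ref{def:bounds} and
Lemma~\ref{lem:height}, $\psi_x$ is a rational point of height $\preccurlyeq d$ of
the definable set
\[
Y=\{\psi\in W(\R):\psi(x_0)\in\cF\cap\pi^{-1}(Z)\}.
\]
There is one such set for each of the finitely many base points $x_0$. Rational
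points of bounded height are finite in number, so it suffices to bound $d$.

Suppose that $d$ is large. By the counting theorem with $\varepsilon$ small, there
are distinct lifts $x,x'$ such that $\psi_x$ and $\psi_{x'}$ lie in one block of
one $Y$. Two points of a block are joined by a semi-algebraic path inside it.
Evaluating at $x_0$ gives a semi-algebraic path from $x$ to $x'$ in $\pi^{-1}(Z)$.

In the bounded realisation, the complex Zariski closure of this path is an
algebraic curve. Some analytic component $C$ of its intersection with $X^+$
contains infinitely many points of the path accumulating at $x$. Then
$x\in C\subseteq\pi^{-1}(Z)$. By Ax-Lindemann $\pi(x)\in Z^{ws}$, a
contradiction.\qed

\section{Polynomial Galois bounds in abelian type}\label{sec:ab}

\begin{theorem}\label{thm:ab}
Let $(G,X)$ be the adjoint of a datum of abelian type. Every class in $X^+$ is
contained in a finite union of classes which has polynomial Galois bounds.
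\end{theorem}

The arithmetic input is the isogeny theorem. It is proved over number fields
in~\cite{MW}, and extended to finitely generated fields by specialisation
in~\cite[\S5]{Orr}.

\begin{theorem}[Masser-W\"ustholz]\label{thm:MW}
Let $A$ be an abelian variety over a finitely generated field $k\subseteq\CC$.
There are $c,\kappa>0$ with the following property. If an abelian variety $A'$ over
a finite extension $L/k$ is isogenous to $A$ over $\ol k$, then there is an isogeny
$A\to A'$ over $\ol k$ of degree at most $c\,[L:k]^\kappa$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:ab}]
By the definition of abelian type, there is a subdatum $(G',X')$ of a Siegel datum,
with $G'\leq GSp(V)$, such that $G'^{\ad}=G$ and $X^+$ is a component of $X'$. By
Proposition~\ref{prop:funct}(1), classes may be computed in $G'$. For $x\in X^+$
let $M'_x\leq G'$ be the Mumford-Tate group. Fix a lattice $V_\Z$. Each $x$ gives a
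Hodge structure on it, hence an abelian variety $A_x$. Given $x_0\in X^+$, let
\[
\cO=\{x\in X^+ : A_x\text{ is isogenous to }A_{x_0}\}.
\]

\emph{The set $\cO$ is a finite union of classes.}
Let $x$ and $x'=\phi\circ x$ be in one class. The inclusion and $\phi$ are two
rational representations of $M'_x$ on $V$. They are isomorphic over $\CC$, hence
over $\Q$. So $A_x$ and $A_{x'}$ are isogenous, and $\cO$ is a union of classes.
Conversely, an isogeny $A_{x_0}\to A_x$ is an element $u\in GL(V)(\Q)$ with
$x=ux_0u^{-1}$. Conjugation by $u$ maps $M'_{x_0}$ onto $M'_x\leq G'$. So $\cO$
lies in the generalised Hecke orbit of $x_0$ for $(G',X')$, and
Proposition~\ref{prop:funct}(3) applies. Choose base points $x_0,\dots,x_m$.

\emph{Galois stability.}
Let $\Gamma$ be the isomorphic image in $G$ of a neat arithmetic subgroup of
$G'^{\der}(\Q)\cap G'^{\der}(\R)^+$ that preserves $V_\Z$. The $A_x$ are the fibres
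of an abelian scheme $\cA\to S$. Let $k$ be a finitely generated field of
definition for $\cA\to S$ and the points $\pi(x_i)$. The set $\pi(\cO)$ consists of
the $s$ with $\cA_s$ isogenous to $\cA_{\pi(x_0)}$, so it is stable under
$\Aut(\CC/k)$. It is countable, so its points are algebraic over $k$.

\emph{The bound.}
Let $x$ be in the class of $x_i$ and let $s=\pi(x)$. Theorem~\ref{thm:MW} gives an
isogeny $u:A_{x_i}\to A_x$ of degree $N\preccurlyeq[k(s):k]$. Both $u$ and
$Nu^{-1}$ map $V_\Z$ into itself. Conjugation by $u$ is the unique
$\Q$-homomorphism $M'_{x_i}\to G'$ sending $x_i$ to $x$. Writing
$q:\Lie G'\to\fg$ for the projection, we get
\[
\psi_x(q(v))=q(uvu^{-1})\qquad\text{for }v\in\Lie M'_{x_i}.
\]
Thus $N\psi_x$ maps the fixed lattice $q(\Lie M'_{x_i}\cap\End V_\Z)$ of
$\fm_{x_i}$ into the fixed lattice $q(\Lie G'\cap\End V_\Z)$ of $\fg$. Hence
$H_f(s)\ll N\preccurlyeq[k(s):k]$.
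\end{proof}

Theorem~\ref{main} is now proved.

\section{Polynomial Galois bounds from the Tate hypothesis}\label{sec:Tate}

\begin{theorem}\label{thm:Tate}
If $x_0$ satisfies the uniform integral Tate conjecture, then its class, viewed in
the adjoint datum, has polynomial Galois bounds.
\end{theorem}

We follow the plan of~\cite[\S\S5--6]{RY2}: bound $\psi_x$ on logarithms of Galois
elements, then compare two convex functions on an apartment. The congruence
filtration in Lemma~\ref{lem:centre} comes from~\cite[App.~B]{RY2}, and
Lemma~\ref{lem:parabolic} is a Lie algebra version of~\cite[Lem.~A.2]{RY2}. The
savings are as follows. A continuity argument along a segment replaces the $p$-adic
Kempf-Ness theorem, Hoffman's bound replaces the slope estimates, and one
application of the Larsen-Pink theorem replaces the finite group theory.

\subsection{Reduction to a local problem}
Replacing $U$ by an open subgroup preserves Def.~\ref{def:Tate}, so we may enlarge
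$E$ and assume $U\leq M(\widehat\Z)$. Let $V_p$ be the image of $U\cap M(\Z_p)$ in
$G^{\ad}(\Q_p)$. From now on $G$, $M$ and $U$ denote the images in $G^{\ad}$. We
view $G$ inside $GL(\fg)$, with the integral structure given by $\fg_\Z$, and put
$n=\dim\fg$. The group $V_p$ is normal in $U$ and lies in $U_p:=U\cap M(\Q_p)$.

Let $T$ be the connected centre of $M$. Write $\fm=\ft\oplus\fm'$, where
$\fm'=\Lie M^{\der}=\Lie M^{\ad}$, and let $\fc$ be the centraliser of $\fm$ in
$\fg$. For large $p$ all these groups and decompositions have good reduction.
Below, ``large $p$'' never depends on the point of the class being considered, and
``bounded'' means bounded independently of that point and of $p$. We use
Def.~\ref{def:Tate} only through two consequences.
\begin{enumerate}
\item[(T1)] For every $p$, the Lie algebra of $V_p$ acts semisimply on
$\fg_{\Q_p}$, with centraliser $\fc_{\Q_p}$.
\item[(T2)] For large $p$, the subgroups of bounded index of $V_p$ act semisimply
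on $\fg_{\ol\F_p}$, with fixed space $\fc_{\ol\F_p}$.
\end{enumerate}
Property (T1) is immediate from part (1). Property (T2) follows from part (2) and
two facts. First, the endomorphisms of a semisimple representation of dimension
$d$ form a semisimple representation if $p>2d$~\cite{Serre}. Second, in very good
characteristic, the fixed space of a subgroup in the Lie algebra of a reductive
group is the Lie algebra of its centraliser~\cite[Th.~1.2]{BMRT}.

Since $\fc\cap\fm'=0$, the actions in (T1) and (T2) are non-trivial on every
non-zero subquotient of $\fm'$.

Let $K\leq G(\widehat\Z)$ be the principal congruence subgroup of level $3$, and
enlarge $E$ so that $U\leq K$. Let $S=\Gamma\backslash X^+$ be the component of
$Sh_K(G,X)$ through the $E$-point $[x_0,1]$. It is defined over $E$, and $\Gamma$
is neat. By~\eqref{eq:rho}, the image of the class of $x_0$ is a Galois-stable
subset of $S(\ol E)$.

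Let $x=\phi\circ x_0$ be in this class, and put $s=\pi(x)$ and $\psi=\psi_x$.
Suppose that $u\in U$ satisfies $[x,\phi(u)]=[x,1]$. Then $\gamma\phi(u)\in K$ for
some $\gamma\in G(\Q)$ fixing $x$. This $\gamma$ centralises $M_x=\phi(M)$. So its
powers are bounded in $G(\A_f)$ as well as in $G(\R)$, and it has finite order. Its
$3$-adic eigenvalues are quotients of those of the commuting elements
$\gamma\phi(u)$ and $\phi(u)$. As $\phi(u)$ has the eigenvalues of $u$, they are
congruent to $1$ modulo $3$. Hence $\gamma=1$. Therefore
\begin{equation}\label{eq:degree}
[E(s):E]=[U:U\cap\phi^{-1}K]\geq\prod_pD_p,
\qquad D_p:=[U_p:U_p\cap\phi^{-1}K].
\end{equation}

Let $\norm{\cdot}$ be the norm on $\fg_{\ol\Q_p}$ defined by $\fg_\Z$. For a
bounded set, let $\norm{\cdot}^+$ be the supremum of $1$ and the norms of its
elements. Then $H_f(s)=\prod_p\norm{\psi(\fm_{\Z_p})}^+$. By~\eqref{eq:degree},
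Theorem~\ref{thm:Tate} follows from the next statement.

\begin{proposition}\label{prop:local}
For each prime $p$ we have $\norm{\psi(\fm_{\Z_p})}^+\preccurlyeq D_p$, with
constants depending on $p$. For large $p$ we have
$\norm{\psi(\fm_{\Z_p})}^+\leq D_p^\kappa$, with $\kappa$ independent of $p$.
\end{proposition}

\subsection{A fixed prime}
By a theorem of Richardson~\cite[Th.~3.6]{Ri88}, in characteristic $0$ a tuple in
$\fg$ has a closed $G$-orbit if the Lie algebra it generates acts semisimply on
$\fg$. In particular the variety $W$ of~\S\ref{sec:count} is closed in
$\Hom(\fm,\fg)$.

Let $v=(v_i)$ be a basis of $\Lie V_p$, so small that $u_i=\exp v_i$ lies in $V_p$
and is congruent to $1$ modulo $p^2$. For each $i$ there is a positive integer
$j\ll D_p$ with $\phi(u_i)^j\equiv1\pmod{p^2}$. Its logarithm $j\ad\psi(v_i)$ is
integral, so $\norm{\psi(v)}^+\ll D_p$.

By (T1) the orbit $G\cdot v$ is closed, and the stabiliser of $v$ contains $Z_G(M)$
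with finite index. So the morphism $\psi\mapsto\psi(v)$ from
$W_{\Q_p}=(G/Z_G(M))_{\Q_p}$ to affine space is finite. The coordinates of $\psi$
thus satisfy fixed monic equations whose coefficients are polynomials in $\psi(v)$.
This gives $\norm{\psi(\fm_{\Z_p})}^+\preccurlyeq\norm{\psi(v)}^+$, and the first
assertion of Proposition~\ref{prop:local}.

\subsection{Structure of the Galois image}
For a finite group $V$, let $V^+$ be the subgroup generated by the elements of
$p$-power order. A surjection $V\to V'$ maps $V^+$ onto $V'^+$.

\begin{lemma}\label{lem:finite}
For large $p$, let $V\trianglelefteq Y$ be the images of $V_p$ and $U$ in
$M^{\ad}(\F_p)$. Then $[V,V]$ and $V^+$ have bounded index in $Y$.
\end{lemma}

\begin{proof}
By (T2), a subgroup of bounded index of $V$ has finite centraliser in
$M^{\ad}(\ol\F_p)$. This centraliser is a linear section of
$M^{\ad}\subseteq\End(\fm')$. By B\'ezout's theorem its order is at most a constant
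$b$ depending only on $M$. Let $p>b$.

By Larsen and Pink~\cite[Th.~0.2]{LP}, $Y$ has normal subgroups
$Y_3\leq Y_2\leq Y_1$ with the following properties: $[Y:Y_1]$ is bounded,
$Y_1/Y_2$ is a product of non-abelian simple groups of Lie type in characteristic
$p$, the group $Y_2/Y_3$ is abelian of order prime to $p$, and $Y_3$ is a
$p$-group.

The group $V$ acts faithfully and semisimply on $\fm'_{\ol\F_p}$, so its normal
$p$-subgroup $V\cap Y_3$ is trivial. Thus $Y_3$ centralises $V$, and $Y_3=1$
because $p>b$. Next, $V$ permutes the at most $n$ eigenspaces of $Y_2$. So a
subgroup of index at most $n!$ centralises $Y_2$, and $|Y_2|\leq b$.

The image of $V_1=V\cap Y_1$ in $Y_1/Y_2$ is normal, so it is a product of some of
the simple factors. Suppose one factor is missing, and lift an element of order $p$
of that factor to $y\in Y_1$. The $V_1$-conjugates of $y$ lie in $yY_2$. So a
subgroup of bounded index of $V$ centralises $y$, and $y$ has order at most $b<p$,
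which is absurd. Hence $V_1$ maps onto $Y_1/Y_2$. This quotient is perfect and
generated by elements of order $p$. So $[V_1,V_1]$ and $V_1^+$ also map onto it,
and they have index at most $b$ in $Y_1$.
\end{proof}

\begin{lemma}\label{lem:centre}
There is $e\geq1$ such that $t^e\in U_p$ for all large $p$ and all $t\in T(\Z_p)$.
\end{lemma}

\begin{proof}
Put $\Delta_p=U\cap M^{\der}(\Q_p)$. Let $Y'_p\trianglelefteq Y_p$ be the images of
$\Delta_p$ and $U$ in $M^{\ad}(\Q_p)$. Since $[U,V_p]\leq\Delta_p$, the group $V_p$
acts trivially on $Y_p/Y'_p$. By (T1) the two groups have the same Lie algebra, so
$[Y_p:Y'_p]$ is finite for every $p$.

For large $p$ and $i\geq1$, let $J_i$ be the kernel of reduction modulo $p^i$ on
$M^{\ad}(\Z_p)$. The group $(Y_p\cap J_i)J_{i+1}/(Y'_p\cap J_i)J_{i+1}$ is a
subquotient of $J_i/J_{i+1}\simeq\fm'_{\F_p}$ on which $V_p$ acts trivially. By
(T2) it vanishes. As $Y'_p$ is closed, it follows that $Y_p\cap J_1\leq Y'_p$. The
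reduction of $Y'_p$ contains $[V,V]$, so $[Y_p:Y'_p]$ is bounded by
Lemma~\ref{lem:finite}. Let $e_1$ be a common multiple of all these indices. The
closed group $U$ contains $\prod_p\Delta_p$, so every $u\in U$ satisfies
\begin{equation}\label{eq:split}
u^{e_1}=\delta z,\qquad\delta\in U\cap M^{\der}(\A_f),\quad z\in U\cap Z(M)(\A_f).
\end{equation}

Now consider $\ab:M\to C=M/M^{\der}$. The group $T(\R)$ fixes $x_0$, so it is
compact. Hence $C(\R)$ is compact and $C(\Q)$ is discrete in $C(\A_f)$. Let $F$ be
the number field $E\cap\ol\Q$ and let $r:\Res_{F/\Q}\mathbb G_m\to C$ be the
reciprocity morphism of $\ab\circ x_0$. It is surjective, because $C$ is the
Mumford-Tate group of $\ab\circ x_0$. By~\eqref{eq:rho} and the definition of the
canonical model of a torus, $r(a)\in C(\Q)\cdot\ab(U)$ for every
$a\in\widehat{O}_F^\times$. The rational factor lies in the maximal compact
subgroup of $C(\A_f)$, hence in a fixed finite group. So a fixed power of $r(a)$
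lies in $\ab(U)$. Surjections of tori split up to isogeny, so a power of
$\ab|_T$ factors through $r$. The resulting map $T\to\Res_{F/\Q}\mathbb G_m$ sends
the compact group $T(\Z_p)$ into $\widehat{O}_F^\times$. We obtain $e_2\geq1$,
independent of $p$, with $\ab(t)^{e_2}\in\ab(U)$ for all $t\in T(\Z_p)$.

Choose $u\in U$ with $\ab(u)=\ab(t)^{e_2}$, and take $z$ as in~\eqref{eq:split}.
Then $zt^{-e_1e_2}$ is an adelic point of the finite group $Z(M)\cap M^{\der}$. If
$e_3$ is the order of that group, then $t^{e_1e_2e_3}=z^{e_3}\in U$.
\end{proof}

\subsection{Large primes}
Let $p$ be large; in particular $p>2n$ and $p\nmid e$. Write $O=\ol\Z_p$. Let
$u\in GL_n(\Z_p)$ have unipotent reduction, so that $(u-1)^n\equiv0\pmod p$. Then
the series $\log u$ converges, and its terms of degree at least $n$ are divisible
by $p$. So $\log u$ is integral, and modulo $p$ the element $u$ is the truncated
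exponential of $\log u$. We identify $\fg$ with $\ad\fg$, so that
$\fg_{\Z_p}=\fg_{\Q_p}\cap\End(\fg_{\Z_p})$ for large $p$. Define
\[
\cL=\ft_{\Z_p}\cup\{\log u : u\in U_p\text{ has unipotent reduction}\}
\subseteq\fm_{\Z_p}.
\]
Since $\psi$ is the restriction of some $\Ad(g)$ with $g\in G(\ol\Q_p)$, the second
assertion of Proposition~\ref{prop:local} follows from Lemmas~\ref{lem:logs}
and~\ref{lem:stable} below.

\begin{lemma}\label{lem:logs}
We have $\norm{\psi(\cL)}^+\leq D_p^3$.
\end{lemma}

\begin{proof}
Let $u\in U_p$ have unipotent reduction. For some $1\leq j\leq D_p$ we have
$\phi(u^j)\in G(\Z_p)$. This element has the characteristic polynomial of $u^j$, so
its reduction is unipotent. Its logarithm $j\psi(\log u)$ is thus integral, and
$\norm{\psi(\log u)}\leq D_p$.

Let $\xi\in\ft_{\Z_p}$. By Lemma~\ref{lem:centre} we may take $u=\exp(ep\xi)$, which
gives $\norm{\psi(\xi)}\leq pD_p$. This suffices if $D_p^2\geq p$.

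Suppose $D_p^2<p$. The $e$-th powers have bounded index in $T(\Z_p)$, so
$T'=T(\Z_p)\cap\phi^{-1}G(\Z_p)$ has index $\ll\sqrt p$ in $T(\Z_p)$. Let
$\chi\neq\chi'$ be weights of $T$ on $\fg$. The points of $T(\F_p)$ at which they
agree lie in the common kernel of the Frobenius conjugates of $\chi/\chi'$. This
kernel has dimension less than $\dim T$ and a bounded number of components. A torus
of dimension $m$ over $\F_p$ has between $(p-1)^m$ and $(p+1)^m$ points. So these
points form a subgroup of index $\gg p$, and $\chi(t)-\chi'(t)$ is a unit for some
$t\in T'$.

By Lagrange interpolation, the projectors onto the weight spaces of $T$ lie in the
algebra $O[T']\subseteq\End(\fg_O)$. So does $\ad\xi$, which is an $O$-linear
combination of them. Conjugating by $g$, we find $\ad\psi(\xi)\in O[\phi(T')]$.
Hence $\psi(\xi)$ is integral.
\end{proof}

\begin{lemma}\label{lem:parabolic}
Let $\fp$ be the Lie algebra of a parabolic subgroup of $G_{\ol\F_p}$. If $\fp$
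contains the reduction of $\cL$, then it contains $\fm_{\F_p}$.
\end{lemma}

\begin{proof}
Let $\fn$ be the Lie algebra of the unipotent radical. Let $h\in\fp$ be the sum of
the fundamental coweights of the simple roots occurring in $\fn$. Then
$[\fp,h]\subseteq\fn$. The eigenvalues of $\ad h$ on $\fg_{\ol\F_p}/\fp$ are
integers between $-n$ and $-1$, so they are non-zero modulo $p$.

Let $\Lambda\leq G(\ol\F_p)$ be the stabiliser of the affine space $h+\fn$. The
reduction of $\cL$ maps $\ol\F_p h+\fn$ into $\fn$. Taking truncated exponentials,
we see that $\Lambda$ contains $\ol V_p^{\,+}$, where $\ol V_p\leq M(\F_p)$ is the
reduction of $V_p$. It also contains $T(\F_p)$, because $\ft_{\Z_p}\subseteq\cL$
and distinct weights of $T$, including the trivial one, have distinct differentials
modulo $p$. The index of $T(\F_p)$ in $Z(M)(\F_p)$ is bounded. So, by
Lemma~\ref{lem:finite}, $\ol V_p\cap\Lambda$ has bounded index in $\ol V_p$.

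By (T2) this subgroup acts semisimply, so it fixes some $h'\in h+\fn$. By (T2)
again, $h'$ commutes with $\fm_{\F_p}$. On $\fg_{\ol\F_p}/\fp$ the operator
$\ad h'$ has the same eigenvalues as $\ad h$, so it is invertible there. Thus
$\fm_{\F_p}\subseteq\ker\ad h'\subseteq\fp$.
\end{proof}

\begin{lemma}\label{lem:stable}
There is $\kappa$ such that, for all large $p$ and all $g\in G(\ol\Q_p)$,
\[
\norm{g\cdot\fm_{\Z_p}}^+\leq\bigl(\norm{g\cdot\cL}^+\bigr)^\kappa .
\]
\end{lemma}

\begin{proof}
The variety $W$ is closed, and the orbit map $G\to W$ is smooth and surjective over
$\Q$. It remains so on the integral models over $\Z_p$ for large $p$. By Hensel's
lemma,
\begin{equation}\label{eq:Hensel}
\text{if $a\in G(\ol\Q_p)$ and $a\cdot\fm_{\Z_p}\subseteq\fg_O$, then
$a|_\fm=k|_\fm$ for some $k\in G(O)$.}
\end{equation}

Both sides of the inequality are unchanged when $g$ is multiplied on the left by
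$G(O)$. By the Cartan decomposition we may thus assume $g\in A(\ol\Q_p)$, for a
split maximal torus $A$ of $G_O$. Write $\fg_O=\bigoplus\fg_\alpha$, where $\alpha$
runs through the roots of $A$ and $0$. Let $\mathcal S$ be $\cL$ or $\fm_{\Z_p}$.
Define $c_\alpha(\mathcal S)\in\Q_{\leq0}\cup\{-\infty\}$ as $\log_p$ of the largest
norm of an $\alpha$-component of an element of $\mathcal S$. Each
$a\in A(\ol\Q_p)$ defines $y\in X_*(A)\otimes\Q$ by $|\alpha(a)|=p^{\alpha(y)}$,
and every rational $y$ arises. We have
\[
\log_p\norm{a\cdot\mathcal S}^+=f_{\mathcal S}(y):=
\max\Bigl\{0,\ \max_\alpha\bigl(\alpha(y)+c_\alpha(\mathcal S)\bigr)\Bigr\}.
\]
We view $f_\cL$ and $f_\fm:=f_{\fm_{\Z_p}}$ as functions on $X_*(A)\otimes\R$.

\emph{We claim that $f_\cL(y)=0$ implies $f_\fm(y)=0$.} The zero set of $f_\cL$ is a
rational polyhedron, so we may assume $y$ rational. Let $\tau\in[0,1]$ be maximal
with $f_\fm(\tau y)=0$. It is rational. Suppose $\tau<1$, let $a$ correspond to
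$\tau y$, and take $k$ as in~\eqref{eq:Hensel}. If $\alpha(y)>0$, then
$\alpha(y)+c_\alpha(\cL)\leq0$ gives $\tau\alpha(y)+c_\alpha(\cL)<0$. So the
reduction of $k\cdot\cL=a\cdot\cL$ lies in
\[
\fp=\bigoplus_{\alpha(y)\leq0}\fg_\alpha\otimes\ol\F_p .
\]
By Lemma~\ref{lem:parabolic}, applied to $k^{-1}\fp$, the reduction of
$k\cdot\fm_{\Z_p}=a\cdot\fm_{\Z_p}$ lies in $\fp$ too. This means that
$\tau\alpha(y)+c_\alpha(\fm_{\Z_p})<0$ whenever $\alpha(y)>0$. So $\tau$ can be
increased, and this contradiction proves the claim.

We now use Hoffman's bound~\cite{Hoffman}. It says that the distance from a point to
the solution set of a consistent finite system of linear inequalities is at most a
constant times the largest violation at that point. The constant depends on the
linear forms only, not on the constant terms. Here the forms are roots, so the
distance from $y$ to $\{f_\cL=0\}$ is at most $\kappa_1f_\cL(y)$, where $\kappa_1$
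depends only on the root system of $G$. The function $f_\fm$ vanishes on that set.
It is Lipschitz, with a constant $\kappa_2$ that also depends only on the root
system. Hence $f_\fm\leq\kappa_1\kappa_2f_\cL$.
\end{proof}

This proves Proposition~\ref{prop:local}, and with it Theorems~\ref{thm:Tate}
and~\ref{main2}.

\end{document}
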